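\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{mathptmx}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem*{question}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\pd}{\partial}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\tw}{\operatorname{tw}}

\begin{document}
\title{Distance in the pants graph is computable and NP-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm for the exact distance between two vertices of the pants graph of a compact orientable surface. When the surface is part of the input, the associated decision problem is NP-complete, both for closed surfaces and for planar surfaces. On surfaces of complexity at most three, including the closed surface of genus two, projection to products of Farey graphs yields a polynomial-time algorithm.
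\end{abstract}

\maketitle

\section{Introduction}

Distances in the pants graph $\Pa(\Sigma)$ of a surface $\Sigma$ carry a great deal of geometric information. Brock showed that they estimate both Weil--Petersson distances and volumes of convex cores of quasi-Fuchsian manifolds \cite{Bro}. These distances are nevertheless difficult to determine. Every vertex of $\Pa(\Sigma)$ has infinite valence, so one cannot simply search for a shortest path, and the distance formula of Masur and Minsky \cite{MM} has a multiplicative error that depends on $\Sigma$.

The curve graph is also locally infinite, but there the difficulty has been overcome. Leasure \cite{Lea} and Shackleton \cite{Sha1} gave algorithms for distance, and Bell and Webb made the computation efficient:

\begin{theorem}\cite{BW}
On a fixed punctured surface, distance in the curve graph can be computed in polynomial time.
\end{theorem}

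For the pants graph, Lackenby and Yazdi have found an upper bound with controlled dependence on the surface:

\begin{theorem}\cite{LY}\label{LY}
The distance between pants decompositions $P$ and $Q$ of $\Sigma$ is bounded by a universal polynomial in $|\chi(\Sigma)|$ and $\log(2+i(P,Q))$.
\end{theorem}

Exact results are scarcer. Shackleton has analyzed geodesics for the five-holed sphere \cite{Sha2}. Taylor and Zupan, extending work of Aramayona, Parlier, and Shackleton \cite{APS}, have proved the following:

\begin{theorem}\cite{TZ}\label{TZ}
Suppose that a multicurve cuts $\Sigma$ into pairs of pants, one-holed tori, and four-holed spheres. Then the pants decompositions containing it span a totally geodesic product of Farey graphs in $\Pa(\Sigma)$.
\end{theorem}

Within such a product, distance is computed by continued fractions. For arbitrary vertices on an arbitrary surface, to our knowledge even the first half of the following question has remained open.

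\begin{question}
Is there an algorithm that computes distance in the pants graph? If so, can it run in polynomial time?
\end{question}

Let \textsc{Pants Distance} be the following problem. The input is a triangulated compact, connected, orientable surface $\Sigma$, two pants decompositions $P$ and $Q$ given by normal coordinates in binary, and an integer $k$. One must decide whether $d(P,Q)\le k$. The \emph{complexity} of a surface of genus $g$ with $b$ boundary components is $\xi=3g+b-3$.

\begin{mtheorem}\leavevmode
\begin{enumerate}
\item \textsc{Pants Distance} lies in NP. In particular, distance in the pants graph is computable.
\item \textsc{Pants Distance} is NP-hard. It remains so when restricted to closed surfaces, or to planar surfaces.
\item Fix $\Sigma$ with $\xi(\Sigma)\le 3$ and vertices $P,P'$ of $\Pa(\Sigma)$. Given a word $f$ in a fixed finite generating set of the mapping class group, one can compute $d(P,fP')$ in time polynomial in the length of the word.
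\end{enumerate}
\end{mtheorem}

The proof of (2) also rules out good approximations:

\begin{corollary}\label{approx}
It is NP-hard to approximate distance in the pants graphs of closed surfaces within any constant factor less than $4-2\sqrt2$.
\end{corollary}

Part (3) draws on the method of \cite{TZ}, which obtains exact information about a path by following it one move at a time and accounting for its effect on subsurfaces. The resulting estimate says that projection to a product of Farey graphs has no multiplicative error, and this is the geometric heart of (3). For (1) we project to annuli instead, and cancel the twisting that a path does in opposite directions about the same curve. For (2) we count the moves that can make two kinds of progress at once.

Two ingredients have close precedents. Irmer \cite{Irm} showed that endpoints with bounded combinatorics are joined by a geodesic with bounded twisting. Theorem \ref{short} below is an effective statement of this kind for arbitrary endpoints, and its proof resembles the known bounds on solutions of exponential equations, as in \cite{BB}. The idea of magnifying a configuration until flip distance detects the largest acyclic set in a conflict graph comes from \cite{BKUV}, and Dorfer \cite{Dor} used it to prove that flip distance for convex polygons is NP-complete.

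We do not determine whether a polynomial-time algorithm exists on each \emph{fixed} surface of complexity four or more.

\section{Preliminaries}

Throughout, $\Sigma$ is compact, connected, and oriented, with $\xi(\Sigma)\ge1$. A \emph{curve} is the isotopy class of a simple loop that is neither trivial nor peripheral. Two curves \emph{cross} if their geometric intersection number $i(\cdot,\cdot)$ is positive. A \emph{multicurve} is a set of curves no two of which cross, and a \emph{pants decomposition} is a maximal multicurve. It has $\xi(\Sigma)$ elements.

Deleting a curve $e$ from a pants decomposition leaves one complementary component that is a one-holed torus or a four-holed sphere. An \emph{elementary move} replaces $e$ by a curve in that component which meets $e$ once or twice, respectively. The component is the \emph{support} of the move. These moves are the edges of $\Pa(\Sigma)$, and $d$ is the resulting metric.

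We write $\Mod(\Sigma)$ for the group of isotopy classes of orientation-preserving homeomorphisms, which may permute boundary components, and $T_e$ for the Dehn twist about $e$. If the support is a torus, the possible replacements for $e$ form one orbit of $\langle T_e\rangle$. Otherwise they form two orbits, distinguished by how they partition the boundary of the support. The letter $C$ denotes a constant that may change from line to line. It is independent of $\Sigma$ unless we say otherwise.

Suppose that $\Sigma$ is triangulated with $t$ triangles. The \emph{weight} of a 1-manifold in general position is the number of points in which it meets the edges. The \emph{norm} $\|\nu\|$ of a multicurve is the least weight of a representative, and it is attained by a normal one. An input pants decomposition is a list of normal coordinates of disjoint representatives of its curves, and we assume that inputs are well formed. Drawing normal arcs as straight segments shows that
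\begin{equation}\label{norms}
i(\alpha,\beta)\le\|\alpha\|\,\|\beta\|
\qquad\text{and}\qquad
\|T_e^n\alpha\|\le\|\alpha\|\,(1+|n|\,\|e\|^2).
\end{equation}

We use two known algorithms, each running in time polynomial in $t$ and the logarithm of the weights. The first decides whether a normal 1-manifold is connected \cite{AHT}. The second computes the geometric intersection number of two normal simple loops \cite{Lac}.

\begin{lemma}\label{small}
Let $\nu$ be a multicurve with a given normal representative of weight $w$.
\begin{enumerate}
\item In time polynomial in $w+t$, one can extend $\nu$ to a pants decomposition whose curves each have norm at most $C(w+t)$.
\item If $\nu$ is a pants decomposition and $\nu'$ results from an elementary move that removes $e$, then $\|T_e^n\nu'\|\le C(w+t)$ for some $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The union of $\nu$ and the 1-skeleton is a graph with at most $C(w+t)$ edges, and its faces are $w+t$ disks.

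For (1), begin with the subgraph consisting of $\nu$, $\pd\Sigma$, and all the vertices, and add the other edges one at a time. Take nested regular neighborhoods of these subgraphs. Each is obtained from the previous one by attaching a band, so their frontiers together cut $\Sigma$ into disks, annuli, and pairs of pants. Each frontier has weight at most $C(w+t)$. Discarding trivial, peripheral, and repeated loops leaves the required pants decomposition.

For (2), any two boundary components of a pair of pants of $\nu$ are joined inside it by an embedded arc that visits each face at most once. If the support is a torus, join the two sides of $e$ in this way and close up along $e$. Otherwise, choose two boundary components of the support that are separated by $e$ but not by its replacement. Join each of them to $e$, connect the two arcs along $e$, and take the frontier of a neighborhood of the resulting arc and the two boundary components. In both cases we obtain a replacement for $e$ in the correct $\langle T_e\rangle$-orbit. It is disjoint from the rest of $\nu$ and has weight at most $C(w+t)$.
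\end{proof}

\section{Subsurface projections}

We begin with annuli. Let $\alpha$ and $\beta$ cross $c$, and realize all three as hyperbolic geodesics. In the annular cover associated to $c$, consider the lifts of $\alpha$ and $\beta$ that join the two ends, all oriented toward the same end. Let $\tw_c(\alpha,\beta)$ be the least algebraic intersection number of such a lift of $\alpha$ with such a lift of $\beta$. This number is unchanged when a mapping class is applied to all three curves. With the appropriate sign convention, \cite[Section 2.4]{MM} gives
\begin{align}
|\tw_c(\alpha,\gamma)-\tw_c(\alpha,\beta)-\tw_c(\beta,\gamma)|&\le C,\label{add}\\
|\tw_c(\alpha,T_c^n\alpha)-n|&\le C.\label{dehn}
\end{align}
The next lemma is standard. We include a proof because we need constants that are independent of $\Sigma$.

\begin{lemma}\label{basic}\leavevmode
\begin{enumerate}
\item If $\alpha$ and $\beta$ cross $c$, then $|\tw_c(\alpha,\beta)|\le 2\,i(\alpha,\beta)$.
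\item Suppose that $\alpha,\beta,e$ have pairwise intersection numbers at most $L$, where $L\ge1$, and that $\alpha$ and $T_e^n\beta$ cross $c$. Then $\tw_c(\alpha,T_e^n\beta)$ is within $CL$ of $n$ if $c=e$, and within $CL$ of $0$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we show that at most two intersection points of a pair of lifts lie over any point $p\in\alpha\cap\beta$. Suppose that $x_0,x_1,x_2$ do. The loops $\alpha$ and $\beta$ based at $p$ freely generate a subgroup of $\pi_1(\Sigma,p)$. Traveling from $x_0$ to $x_j$ along one lift and returning along the other gives an element $\alpha^{r_j}\beta^{s_j}$, where $r_j,s_j\ne0$ and $r_1\ne r_2$. These two elements do not commute in the free group. However, both lie in the cyclic group carried by the annulus, a contradiction.

For (2), the case $c=e$ follows from (1), \eqref{add}, and \eqref{dehn}. If $e$ crosses $c$, apply \eqref{add} to $\alpha$, $e$, $T_e^n\beta$, and use (1) together with $i(e,T_e^n\beta)=i(e,\beta)$. In the remaining case, $T_e$ fixes $c$, and there is a curve $\delta$ that crosses $c$ but not $e$. Then $\tw_c(\delta,T_e^n\beta)=\tw_c(\delta,\beta)$. By \eqref{add}, $\tw_c(\alpha,T_e^n\beta)$ is within $C$ of $\tw_c(\alpha,\beta)$, and (1) applies.
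\end{proof}

A finite set $\mu$ of curves \emph{fills} if every curve crosses one of its members.

\begin{lemma}\label{untwist}
Suppose that $\mu$ fills, and let
\[ f=h_0\,T_{e_1}^{n_1}\,h_1\cdots T_{e_k}^{n_k}\,h_k\in\Mod(\Sigma). \]
Let $L\ge1$ bound $i(\alpha,\beta)$, $i(\alpha,e_j)$, and $i(\alpha,h_j\beta)$ for all $\alpha,\beta\in\mu$ and all $j$. Let $g_j$ be the product of the factors preceding $T_{e_j}^{n_j}$, and put $c_j=g_j(e_j)$. Let $c$ be any curve, and choose $\alpha,\beta\in\mu$ so that $\alpha$ and $f\beta$ cross $c$.
\begin{enumerate}
\item The sum of the $n_j$ with $c_j=c$ is within $C(k+1)L$ of $\tw_c(\alpha,f\beta)$.
\item Suppose that $\sum|n_j|$ is minimal among all choices of exponents that give the same $f$. Then, whenever $c_j=c$,
\[ |n_j|\le|\tw_c(\alpha,f\beta)|+C(k+1)L. \]
\end{enumerate}
\end{lemma}

\begin{proof}
For each initial subproduct $g$ choose a curve of $g\mu$ that crosses $c$, starting with $\alpha$ and ending with $f\beta$. Apply Lemma \ref{basic} to consecutive choices, after translating by $g^{-1}$. Their twisting about $c$ is within $CL$ of $n_j$ across a factor $T_{e_j}^{n_j}$ with $c_j=c$, and within $CL$ of $0$ across any other factor. Summing with \eqref{add} proves (1).

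For (2), it suffices to show that the exponents in this sum cannot have opposite signs. Suppose that $i<j$, $c_i=c_j=c$, and $n_i>0>n_j$; the other case is symmetric. Lowering $n_i$ by one multiplies every later subproduct on the left by $T_c^{-1}$. In particular, $c_j$ is still equal to $c$. Raising $n_j$ by one then multiplies the whole product on the left by $T_c$. This restores $f$ and contradicts minimality.
\end{proof}

We now turn to subsurfaces of complexity one. Let $F$ be a product of Farey graphs as in Theorem \ref{TZ}, and let $Y$ be the union of the corresponding one-holed tori and four-holed spheres. The metric on $F$ is the sum of the metrics on its factors, and by Theorem \ref{TZ} it agrees with $d$. Subsurface projection assigns to each pants decomposition $\nu$ a subset of $F$ of bounded diameter. Choose a point $\pi(\nu)$ of this subset, noting that $\pi$ is the identity on $F$.

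Taylor and Zupan write $d_Y(\nu,\nu')$ for the greatest distance from a point of the projection of $\nu$ to the projection of $\nu'$. This quantity satisfies the triangle inequality. They prove \cite[Theorem 4.1]{TZ} that in any path $\nu_0,\dots,\nu_p$ with $p\ge|\chi(Y)|$, one may reorder commuting moves so that $d_Y(\nu_0,\nu_q)\le q$ for some $q>0$. Apply this repeatedly until fewer than $|\chi(Y)|$ moves remain. Each remaining move changes the projection by a bounded amount \cite{MM}, so
\begin{equation}\label{lip}
d(\pi(\nu),\pi(\nu'))\le d(\nu,\nu')+C_\Sigma
\end{equation}
for all $\nu$ and $\nu'$. It is essential in the next lemma that the coefficient of $d(\nu,\nu')$ is exactly one.

\begin{lemma}\label{grid}
For each $r$ there is $r_1=r_1(r,\Sigma)$ with the following property. Let $\gamma$ be a geodesic in the $r$-neighborhood of $F$, and let $x,y\in F$ be within $r$ of its two endpoints. In each factor of $F$, choose any path from the coordinate of $x$ to that of $y$. Then $\gamma$ lies in the $r_1$-neighborhood of the product of these paths.
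\end{lemma}

\begin{proof}
Let $z$ be a vertex of $\gamma$. By \eqref{lip}, we have $d(z,\pi(z))\le2r+C_\Sigma$ and
\[ d(x,\pi(z))+d(\pi(z),y)\le d(x,z)+d(z,y)+2C_\Sigma\le d(x,y)+4r+2C_\Sigma. \]
The defect in the triangle inequality for $x,\pi(z),y$ is the sum of the nonnegative defects in the factors, so each of these is bounded. The Farey graph is quasi-isometric to a tree. Hence each coordinate of $\pi(z)$ is boundedly close to a geodesic between the coordinates of $x$ and $y$, and therefore to every path between them.
\end{proof}

\section{Proof of the main theorem}

The three parts of the Main Theorem come from Theorems \ref{short}, \ref{beads}, and \ref{low}. The first of these reduces the search for a geodesic to a finite set.

\begin{theorem}\label{short}
Let $k=d(P,Q)\ge1$ and $N=\|P\|+\|Q\|+t$. There is a geodesic from $P$ to $Q$ in which every curve $c$ satisfies
\[ \log\|c\|\le Ck(k+\log N). \]
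\end{theorem}

\begin{proof}
Let $\nu_0,\dots,\nu_k$ be any geodesic from $P$ to $Q$. We first construct a path $\bar\nu_0=P,\bar\nu_1,\dots,\bar\nu_k$, whose $j$th move removes a curve $e_j$, and integers $n_j$ such that
\begin{equation}\label{shape}
\nu_j=f_j\bar\nu_j,\qquad f_j=T_{e_1}^{n_1}\cdots T_{e_j}^{n_j}.
\end{equation}
Suppose this has been done up to $j-1$. Then $f_{j-1}^{-1}\nu_j$ is obtained from $\bar\nu_{j-1}$ by a move that removes some curve $e_j$. By Lemma \ref{small}(2), we may write it as $T_{e_j}^{n_j}\bar\nu_j$ with $\|\bar\nu_j\|\le C(\|\bar\nu_{j-1}\|+t)$.

Let $\mu$ consist of the curves of $P$ together with one replacement for each, chosen by Lemma \ref{small}(2). Then $\mu$ fills. All curves of $\mu$, $Q$, and the $\bar\nu_j$ have norm at most $C^kN$, so their pairwise intersection numbers are at most $L=(C^kN)^2$.

Now fix the $\bar\nu_j$. Since $T_{e_j}$ fixes $\bar\nu_{j-1}$, formula \eqref{shape} defines a path of length $k$ from $P$ for \emph{every} choice of exponents. Among the choices for which this path ends at $Q$, take one that minimizes $\sum|n_j|$. We bound $n_j$ by considering the curve $c=f_{j-1}(e_j)$.

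If $c\in Q$, then changing $n_j$ multiplies $f_k$ on the left by a power of $T_c$, which fixes $Q$. Thus $n_j=0$. Otherwise $c$ crosses a curve $q=f_k(\bar q)$ of $Q$, where $\bar q\in\bar\nu_k$. Choose $\alpha,\beta\in\mu$ so that $\alpha$ and $f_k\beta$ cross $c$. By \eqref{add} and Lemma \ref{basic}(1),
\[ |\tw_c(\alpha,f_k\beta)|\le2\,i(\alpha,q)+2\,i(\bar q,\beta)+C\le CL. \]
Lemma \ref{untwist}(2), with every $h_j$ trivial, now gives $|n_j|\le CkL$.

Every curve of the new geodesic is therefore obtained from a curve of norm at most $C^kN$ by applying at most $k$ of the maps $T_{e_j}^{n_j}$. By \eqref{norms}, each of these multiplies norms by at most $1+CkL^2$. Taking logarithms completes the proof.
\end{proof}

Next we encode a graph in a pair of pants decompositions. A \emph{pattern} on a surface $S$ consists of loops $a_1,\dots,a_n,b_1,\dots,b_n$ and arcs $\ell_1,\dots,\ell_n$, all embedded, such that:
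\begin{itemize}
\item the $a_v$ are disjoint and represent distinct curves, and so are the $b_v$;
\item $a_u$ and $b_v$ meet only if they cross, and $a_v$ misses $b_v$;
\item $\ell_v$ joins $a_v$ to $b_v$ and is otherwise disjoint from all the loops and the other arcs;
\item a regular neighborhood $H_v$ of $a_v\cup\ell_v\cup b_v$ is a $\pi_1$-injective pair of pants.
\end{itemize}
We assume that the pattern lies in the 1-skeleton of a triangulation with $s$ triangles. Define a directed graph on $\{1,\dots,n\}$ by writing $u\to v$ when $a_u$ crosses $b_v$. Let $\kappa$ be the largest size of an \emph{acyclic} set, that is, a set of vertices spanning no directed cycle.

\begin{theorem}\label{beads}
Given a pattern and an integer $m\ge2$, one can construct, in time polynomial in $s$ and $m$, a triangulated surface $\Sigma$ with pants decompositions $P$ and $Q$ such that
\[ |d(P,Q)-m(2n-\kappa)|\le p(s,\log m), \]
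where $p$ is a universal polynomial. If $S$ is planar or closed, then so is $\Sigma$.
\end{theorem}

We first describe the construction. Along each $\ell_v$ remove $m$ small disks, called \emph{beads}, numbered from $a_v$ toward $b_v$. If $S$ has boundary, the result is $\Sigma$. If $S$ is closed, glue a one-holed torus in place of each bead. In that case every multicurve below is understood to include the boundary of each torus and one fixed curve inside it.

For $0\le i\le m$, let $a_v^i$ be obtained by pushing a finger of $a_v$ along $\ell_v$ past the first $i$ beads. Let $b_v^i$ be obtained by pushing a finger of $b_v$ past the last $i$ beads. For $2\le i\le m$, let $e_v^i$ encircle the segment of $\ell_v$ that carries the last $i$ beads. Put
\[ A_v=\{a_v^0,\dots,a_v^m\},\quad B_v=\{b_v^0,\dots,b_v^m\},\quad E_v=\{e_v^2,\dots,e_v^m\}. \]
Triangulate $\Sigma$ so that the number of triangles and the weights of all these loops and of the $\pd H_v$ are polynomial in $s$ and $m$. Use Lemma \ref{small}(1) to extend $\bigcup A_v$ to $P$ and $\bigcup B_v$ to $Q$. Theorem \ref{beads} follows from the next two lemmas.

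\begin{lemma}
We have $d(P,Q)\ge m(2n-\kappa)-n$.
\end{lemma}

\begin{proof}
For $u\ne v$, the curves $a_u^i$ and $b_v^j$ cross exactly when $u\to v$. Indeed, they are disjoint otherwise, and refilling the beads with disks cannot increase intersection number. Moreover, for $i\ge1$ the curve $a_v^i$ crosses $b_v^m$, and $b_v^i$ crosses $a_v^m$. This can be seen from the way they partition the boundary of the planar surface obtained by removing the beads from $H_v$. Thus $a_v^i\notin Q$ and $b_v^i\notin P$ for $i\ge1$.

Consider any path from $P$ to $Q$. Call a move \emph{opening} if it removes some $a_v^i$, $i\ge1$, for the first time. Call it \emph{closing} if it introduces some $b_v^j$, $j\ge1$, for the last time. There are $mn$ moves of each kind, so it suffices to show that at most $m\kappa+n$ moves are of both kinds.

Such a move replaces some $a_u^i$ by some $b_v^j$. If $u\ne v$, then $u\to v$, so $b_v^j$ crosses every curve of $A_u$. The move is then the last opening move for the index $u$. This accounts for at most $n$ moves.

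Let $I$ be the set of $v$ for which a move of both kinds occurs with $u=v$, and choose one such move, at time $\tau_v$, for each $v\in I$. A curve of $A_v$ is present at all times before this move, and a curve of $B_v$ is present at all times after it. If $u,v\in I$ and $u\to v$, then no curve of $A_u$ can be present together with a curve of $B_v$, so $\tau_u<\tau_v$. Hence $I$ is acyclic. Each element of $I$ accounts for at most $m$ moves, and the lemma follows.
\end{proof}

\begin{lemma}
We have $d(P,Q)\le m(2n-\kappa)+p(s,\log m)$.
\end{lemma}

\begin{proof}
We use three operations on the $v$th string of beads. We omit the subscript $v$.
\begin{itemize}
\item \emph{Transfer} takes place in $H$. For $i=m,\dots,1$ in turn, replace $a^i$ by $b^{m-i+1}$.
\item \emph{Storage} takes place between $a^0$ and $a^m$. For $i=m-1,\dots,1$, replace $a^i$ by $e^{m-i+1}$.
\item \emph{Retrieval} takes place between $b^0$ and $b^m$. For $j=m,\dots,2$, replace $e^j$ by $b^{j-1}$.
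\end{itemize}
Each replacement exchanges two curves that meet twice in a four-holed sphere. Thus, provided that the boundary of the indicated region is present, these are sequences of $m$, $m-1$, and $m-1$ elementary moves. They lead from $A$ to $B$, from $A$ to $E$, and from $E$ to $B$, respectively.

Choose an acyclic set $I$ of size $\kappa$, ordered so that $u$ precedes $v$ whenever $u\to v$. First store all the strings outside $I$, then transfer those in $I$ in order, and finally retrieve the stored strings. These operations use at most $m(2n-\kappa)$ moves.

Between operations, each string is in one of the states $A_v,E_v,B_v$. Let $\Gamma$ be the union of the current states. If $A_u$ and $B_v$ are both current, then $u,v\in I$ and $v$ precedes $u$, so $u\not\to v$. Hence $\Gamma$ is a multicurve. The region used by an operation also misses the current states of all the other strings. For storage and retrieval this is immediate. For the transfer of $v$, the region $H_v$ meets $A_u$ only if $u\to v$, and it meets $B_w$ only if $v\to w$. By our choice of order, neither state is current.

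Before each operation, use Lemma \ref{small}(1) to extend the union of $\Gamma$ and the boundary of its region to a pants decomposition, ignoring peripheral and repeated loops. It remains to connect the end of each operation to the start of the next, and likewise at $P$ and $Q$. There are at most $2n+1$ such gaps.

The two ends of a gap contain a common $\Gamma$. Since each state has at least $m-1$ curves, $\Gamma$ is at most $\xi(S)+n\le Cs$ curves short of a pants decomposition. Its complementary components other than pairs of pants therefore have total complexity at most $Cs$, regardless of $m$. The intersection number of the two ends is polynomial in $s$ and $m$, by \eqref{norms}. Applying Theorem \ref{LY} in these components closes the gap with a number of moves polynomial in $s$ and $\log m$.
\end{proof}

We come to surfaces of low complexity. Until the end of the proof of Theorem \ref{low}, fix $\Sigma$ with $\xi(\Sigma)\le3$ and a finite generating set of $\Mod(\Sigma)$, with word length $|\cdot|$. Fix also a finite set of \emph{standard} vertices that meets every orbit. Constants and polynomials may depend on these choices. Equality of mapping classes can be tested in polynomial time \cite{Mos}, and normal coordinates for the image of a fixed curve can be computed in polynomial time by applying one generator at a time.

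\begin{theorem}\label{low}
For standard vertices $P,P'$ and a word $f$ of length $n$, a geodesic from $P$ to $fP'$ can be found in time polynomial in $n$.
\end{theorem}

A \emph{flat} is the product of Farey graphs determined by a curve that cuts $\Sigma$ into two surfaces of complexity one. If $\xi(\Sigma)\le2$, there are no flats and $\Pa(\Sigma)$ is hyperbolic \cite{BF}. If $\xi(\Sigma)=3$, then $\Pa(\Sigma)$ is strongly hyperbolic relative to its flats \cite{BM}. We need two standard consequences of relative hyperbolicity \cite{DS,Sis}.
\begin{enumerate}
\item[(R1)] For each $r$, the intersection of the $r$-neighborhoods of two distinct flats has uniformly bounded diameter.
\item[(R2)] For each $D$ there is an $r$ with the following property. Suppose that the corresponding endpoints of geodesics $\gamma,\gamma'$ are within $D$. Then each vertex of $\gamma'$ is either within $r$ of $\gamma$, or lies on a subpath of $\gamma'$ that stays within $r$ of a flat and has both endpoints within $r$ of $\gamma$.
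\end{enumerate}
These statements do not locate a geodesic inside the neighborhood of a flat. That is the role of Lemma \ref{grid}.

A \emph{frame} is a pair $(g,\rho)$ with $g\in\Mod(\Sigma)$ and $\rho$ standard. It \emph{lies over} the vertex $g\rho$ and has \emph{length} $|g|$. The neighbors of $\rho$ obtained by removing $e\in\rho$ are the vertices $T_e^jh\rho'$, where $j\in\Z$ and $(h,\rho')$ ranges over a fixed list of at most two frames. We call the passage
\[ (g,\rho)\longmapsto(gT_e^jh,\rho') \]
a \emph{step} with exponent $j$. The twists about the curves of $\rho$ generate a finite-index subgroup of its stabilizer. Hence two frames $(g,\rho)$ and $(g',\rho')$ over the same vertex differ by a \emph{change of frame}, in which $g$ is multiplied on the right by powers of these twists and then by one of finitely many mapping classes.

\begin{lemma}\label{frames}
Suppose that a path of length $k$ joins $g\rho$ to $g'\rho'$. Then $(g,\rho)$ is joined to $(g',\rho')$ by $k$ steps and a change of frame, with all exponents at most $C(k+|g|+|g'|+1)$ in absolute value. If a subpath of the original path lies in a flat, then the corresponding subpath of the new one lies in some flat.
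\end{lemma}

\begin{proof}
Lift the path to a sequence of steps followed by a change of frame. This writes $g^{-1}g'$ in the form of Lemma \ref{untwist}, with $\mu$ and $L$ fixed. Minimize the sum of the absolute values of the exponents. Lemma \ref{untwist}(1), applied to a word in the generators with all twist exponents zero, shows that $|\tw_c(\alpha,g^{-1}g'\beta)|\le C(|g|+|g'|+1)$. The bound now follows from Lemma \ref{untwist}(2). Finally, changing exponents affects neither which curves persist through which steps nor their topological types.
\end{proof}

In particular, we have the following for each fixed $r$.
\begin{enumerate}
\item[($*$)] Given a word for a frame $(g,\rho)$ and a number $W$, one can list, in time polynomial in $W$ and the length of the word, a set that contains all frames of length at most $W$ lying over the $r$-ball about $g\rho$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{low}]
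We first explain how to compute a product of paths as in Lemma \ref{grid}. Suppose that $(g,\rho)$ and $(g',\rho')$ lie over a common flat. Then so do $\rho$ and $g^{-1}g'\rho'$. Let $Y_1,Y_2$ be the two subsurfaces of this latter flat. The slope of $g^{-1}g'\rho'$ in $Y_i$ can be computed from its intersection numbers with three fixed curves. The continued fraction of this slope has at most $C(|g|+|g'|+1)$ terms. Its coefficients satisfy the same bound, since they are twisting numbers about the convergents, up to a factor of two and a bounded error.

The Euclidean algorithm therefore yields words $u_i$ of polynomial length such that $u_1u_2\rho=g^{-1}g'\rho'$. Here $u_i$ is a word in the twists about the curve of $\rho$ in $Y_i$ and a fixed Farey neighbor, with half twists used if $Y_i$ is planar. As $u_i'$ ranges over the prefixes of $u_i$, the frames $(gu_1'u_2',\rho)$ lie over a product of two paths joining $g\rho$ to $g'\rho'$. Call this set the \emph{grid} of the two frames.

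Let $f_j$ be the prefix of $f$ of length $j$. Consecutive vertices $f_jP'$ are a bounded distance $D$ apart, so $d(P,f_jP')\le C(n+1)$. By Lemma \ref{frames}, there is $M=C(n+1)$ such that, for each $j$, some geodesic from $P$ to $f_jP'$ is given by steps from $(1,P)$ with exponents at most $M$ in absolute value. Call such a geodesic \emph{tame}. Its frames have length at most $C(n+1)^2$.

We compute tame geodesics for $j=0,1,\dots,n$ in turn, the first being fixed in advance. Suppose that $\gamma$ is the one for $j$. Let $r$ be given by (R2), and form three sets of frames:
\begin{itemize}
\item $X_1$ is obtained by applying ($*$), with radius $2r$, to the frames of $\gamma$;
\item $X_2$ consists of the frames of $\gamma$ and the grids of all pairs in $X_1$ that lie over a common flat;
\item $X_3$ is obtained by applying ($*$), with a large constant radius $R$, to the frames of $X_2$.
\end{itemize}
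In both applications $W$ is a sufficiently large fixed polynomial in $n$. All three sets are computed in polynomial time.

We claim that $X_3$ contains every frame of every tame geodesic $\gamma'$ for $j+1$. It is enough to show that each vertex $z$ of $\gamma'$ is boundedly close to a vertex beneath $X_2$. This is clear if $z$ is within $r$ of $\gamma$. Otherwise (R2) provides a subpath through $z$ that stays within $r$ of a flat $F$, and vertices $p,q$ of $\gamma$ within $r$ of its endpoints. If a second flat also passes within $2r$ of both $p$ and $q$, then (R1) bounds $d(p,q)$, and again $z$ is close to $\gamma$.

We may thus assume that $F$ is the only such flat. Join $p$ to $q$ by a path of length at most $C(n+1)$ that lies in $F$ except for at most $2r$ moves at each end. Apply Lemma \ref{frames} to this path and the frames of $\gamma$ over $p$ and $q$. The middle of the new path lies in a flat that passes within $2r$ of $p$ and $q$, so this flat is $F$. The frames at the two ends of the middle portion have polynomial length, and hence belong to $X_1$. By Lemma \ref{grid}, applied with $3r$, the vertex $z$ is boundedly close to their grid. This proves the claim.

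Now search $X_3$ for a shortest sequence of steps, with exponents at most $M$ in absolute value, from $(1,P)$ to a frame over $f_{j+1}P'$. By the claim, the result is a tame geodesic. We record its frames as products of these steps, so the bounds on length do not grow with $j$, and the total running time is polynomial.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
For (1), Theorems \ref{LY} and \ref{short} provide a geodesic whose curves can all be written down with polynomially many bits. This is our certificate. To verify a move from $e$ to $e'$, check that $e'$ is connected, that it crosses none of the retained curves, and that $i(e,e')$ is $1$ or $2$.

If $i(e,e')=2$, we must also check that the support is a four-holed sphere. This holds exactly when the class of $e$ in $H_1(\Sigma,\pd\Sigma;\Z/2)$ lies in the span of the retained curves. Indeed, in a four-holed sphere $e$ is homologous to the sum of two boundary components, while in a one-holed torus some curve meets $e$ once and misses the retained curves. The test is linear algebra on normal coordinates modulo two. Finally, check that the path has length at most $k$ and that its last vertex has intersection number zero with $Q$. Thus \textsc{Pants Distance} is in NP, and an exhaustive search for certificates computes the distance.

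For (2), choose $m$ in Theorem \ref{beads} to be a polynomial in $s$ so large that the error is less than $m/3$. Then, for every integer $j$,
\[ \kappa\ge j\quad\Longleftrightarrow\quad d(P,Q)\le m(2n-j)+\lfloor m/2\rfloor. \]
It remains to find patterns for which $\kappa$ is hard to compute. We reduce from the maximum independent set problem, which is NP-hard even for planar graphs \cite{GJS}.

\smallskip
\noindent\emph{Closed surfaces.} Let $G$ be any graph. For each vertex $v$, take two circles $a_v,b_v$ joined by an arc $\ell_v$. For each ordered pair $(u,v)$ of adjacent vertices, identify a new point of $a_u$ with a new point of $b_v$. Thicken this 1-complex to an oriented surface in which the identified points are transverse crossings, and close it up by attaching a connected surface of genus one along the entire boundary. The result is a pattern in which $u\to v$ exactly when $u$ and $v$ are adjacent. Its acyclic sets are the independent sets of $G$.

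\smallskip
\noindent\emph{Planar surfaces.} Let $G$ be drawn in the sphere, and form $G'$ by placing two new vertices on each edge. This raises the independence number by the number of edges of $G$. Identify the new vertices with the half-edges of $G$. We will draw two arcs $\alpha_x,\beta_x$ for each vertex $x$ of $G'$.

For a half-edge $u$ ending at a vertex $v$ of $G$, draw $\beta_u$ along its left side and $\alpha_u$ along its right side, as seen when facing $v$. Where two half-edges $u,w$ meet, $\alpha_u$ abuts $\beta_w$ and $\beta_u$ abuts $\alpha_w$. Extend the arcs slightly so that each of these two pairs crosses.

Near $v$, arrange that its half-edges $u_1,\dots,u_q$ arrive side by side from below. From left to right we then see
\[ \beta_{u_1},\alpha_{u_1},\beta_{u_2},\alpha_{u_2},\dots,\beta_{u_q},\alpha_{u_q}. \]
Lead the $\beta$'s to the left and the $\alpha$'s to the right, preserving the order within each family. In doing so, $\alpha_{u_i}$ crosses $\beta_{u_j}$ exactly when $i<j$. Draw a short arc $\alpha_v$ across the ends of the $\beta$'s and a short arc $\beta_v$ across the ends of the $\alpha$'s.

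Let $a_x$ and $b_x$ bound thin neighborhoods of $\alpha_x$ and $\beta_x$, and join them by a short arc $\ell_x$ that meets nothing else. Remove two small disks from each complementary region of the whole figure. This makes all the loops and intersections essential, so we have a pattern on a planar surface. Its directed graph has both orientations of every edge of $G'$, together with the edges $u_i\to u_j$, $i<j$, at each vertex of $G$. These additional edges form vertex-disjoint acyclic graphs. Hence the acyclic sets are exactly the independent sets of $G'$.

\smallskip
Both patterns can be constructed in polynomial time, which proves (2). Part (3) is Theorem \ref{low}, with $P$ and $P'$ included among the standard vertices.
\end{proof}

\begin{proof}[Proof of Corollary \ref{approx}]
For each $\epsilon>0$, it is NP-hard to distinguish $n$-vertex graphs with independence number at least $(1-1/\sqrt2-\epsilon)n$ from those with independence number at most $\epsilon n$ \cite{KMS1,KMS2}. For the closed surfaces constructed above, $d(P,Q)/m$ is at most $(1+1/\sqrt2+\epsilon)n+1/3$ in the first case and at least $(2-\epsilon)n-1/3$ in the second. As $\epsilon\to0$ and $n\to\infty$, the ratio of these bounds tends to $4-2\sqrt2$.
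\end{proof}

\end{document}
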